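\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ann}{\operatorname{ann}}

\begin{document}

\title{Nil algebras of Gelfand--Kirillov dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a representation graph $F$ with signed edges we attach a graded algebra $A_F$. We read off from $F$ the growth of $A_F$ and a criterion for it to be nil. Over every field, countable or not, this gives a two-generated nil algebra of Gelfand--Kirillov dimension two, with growth as close to quadratic as one wishes.

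We then show that, over any field, the Gelfand--Kirillov dimensions of finitely generated nil algebras are exactly $0$ and the elements of $[2,\infty]$, and that the growth of any finitely generated algebra is attained by a nil algebra up to a polynomial factor. In an appendix, a module built on a generic infinite path is used to prove that algebras of quadratic growth have finite classical Krull dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1964 Golod~\cite{G} answered the problems of Kurosh and Levitzki by constructing, over every field, a finitely generated nil algebra of infinite dimension. His algebras grow exponentially, and for four decades it was not known whether polynomial growth forces a finitely generated nil algebra to be finite-dimensional. Lenagan and Smoktunowicz~\cite{LS} showed that it does not, by producing an example of Gelfand--Kirillov dimension at most $20$ over any \emph{countable} field. Together with Young they lowered the bound to $3$~\cite{LSY}.

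These constructions treat the elements of the algebra one at a time, which is where countability enters. Over a general field, Bell and Young~\cite{BY} obtained nil algebras whose growth stays below any given superpolynomial function. In dimension two, Jacobson radical algebras are known over countable fields~\cite{Ba,SB}, but the examples in those papers are not nil. This line of work (see also~\cite{Z}) leaves two questions which, to the best of our knowledge, have remained open:
\begin{enumerate}[(a)]
\item Is there an infinite-dimensional finitely generated nil algebra of finite Gelfand--Kirillov dimension over an uncountable field?
\item Is there, over any field at all, a finitely generated nil algebra of Gelfand--Kirillov dimension two?
\end{enumerate}

Our terminology comes from the theory of Leavitt path algebras. Chen~\cite{C} built simple modules for these algebras out of infinite paths. Hazrat, Preusser and Shchegolev~\cite{HPS} replaced the path by a labelled graph, called a \emph{representation graph}. Its vertices form a basis of the module, a generator moves a vertex along the edge with the matching label, and properties of the module become statements about the words that can be read in the graph. We start from the graph and let it define the algebra.

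In this note we answer both questions positively, over every field. For any function $\omega$ tending to infinity we construct an infinite-dimensional graded nil algebra $A$ on two generators with
\[\dim A_n\leq n\,\omega(n)\quad\text{for all large }n\]
(Theorem~\ref{thmmain}). Moreover, $A$ stays nil after passing to matrices and extending scalars to any commutative algebra.

As an illustration, consider the following graph, in which one edge carries a minus sign.
\begin{equation}\label{diamond}
\xymatrix@R=8pt@C=30pt{
&\bullet\ar[dr]^{y}&\\
u\ar[ur]^{x}\ar[dr]_{y}&&v\\
&\bullet\ar[ur]_{-x}&}
\end{equation}
Here $u\cdot xy=v$ and $u\cdot yx=-v$. Both words move $u$ across the graph, and yet $u\cdot(\lambda x+\mu y)^2=0$ for all scalars $\lambda,\mu$ at once. The reason is that $xy-yx$ is an identity of $1\times1$ matrices. The powers of an arbitrary element are governed by $d\times d$ matrices for some $d$, so they are stopped by a finite graph that encodes an identity of $d\times d$ matrices. We assemble such graphs, for all $d$, into one infinite graph. Each of them costs only a constant factor in the growth, and this cost can be postponed for as long as we like.

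In Section~\ref{secgrowth} we prescribe the growth. Theorem~\ref{thmgk} realises every real number $\alpha\geq2$ as the Gelfand--Kirillov dimension of a nil algebra over any field. This was known for $\alpha\geq 8$ over countable fields~\cite{AAJZ}. Theorem~\ref{thmall} realises the growth function of any finitely generated algebra up to a factor $n^6$. The closest earlier result, due to Greenfeld and Zelmanov~\cite{GZ}, allows a slow distortion of the argument in addition to the error term.

Several ingredients are borrowed. Building an algebra through a rapidly increasing sequence of scales, and bounding its growth by cutting words at those scales, follows~\cite{LS,LSY}. The passage from powers of an element to matrices is Sch\"utzenberger's description of rational series~\cite{Sch}. Our blocks are algebraic branching programs in the sense of Nisan~\cite{N}. The point we add is to place polynomial identities inside the graph.

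We do not know whether $\omega$ can be taken constant (Question~\ref{quest}). Appendix~\ref{app}, which is independent of the rest, shows that exactly quadratic growth is a real restriction on the prime spectrum.

Throughout, $K$ is an arbitrary field, and algebras are associative $K$-algebras, not necessarily unital. For an algebra $A$ with a fixed finite generating set, $\gamma_A(n)$ is the dimension of the span of the nonempty products of at most $n$ generators, and $\GK A=\limsup_n\log\gamma_A(n)/\log n$. We write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. Logarithms are taken to base $2$.

\section{The algebra of a representation graph}

Let $\Sigma$ be a finite alphabet and $K\langle\Sigma\rangle$ the free unital algebra on $\Sigma$. We denote by $\langle\,,\rangle$ the bilinear form on $K\langle\Sigma\rangle$ for which the words are orthonormal.

\subsection{Representation graphs with signs}
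The first condition below is the definition in~\cite[Appendix~A]{HPS} for a graph with one vertex and a loop for each letter. We add signs and heights.

\begin{definition}\label{defrep}
A \emph{representation graph} over $\Sigma$ is a directed graph $F=(F^0,F^1,s,r)$ with a \emph{label} map $\phi:F^1\to\Sigma$, a \emph{sign} map $\varepsilon:F^1\to\{1,-1\}$ and a \emph{height} map $h:F^0\to\N_0$, such that:
\begin{enumerate}
\item no vertex emits two edges with the same label;
\item $h(r(f))=h(s(f))+1$ for every $f\in F^1$.
\end{enumerate}
\end{definition}

Let $V_F$ be the vector space with basis $F^0$. It becomes a right $K\langle\Sigma\rangle$-module if for $u\in F^0$ and $a\in\Sigma$ we put
\[u\cdot a=\begin{cases}\varepsilon(f)\,r(f),&\text{if }s(f)=u\text{ and }\phi(f)=a\text{ for some }f\in F^1,\\0,&\text{otherwise.}\end{cases}\]
The \emph{algebra of $F$}, denoted by $A_F$, is the algebra of polynomials without constant term, modulo those that annihilate $V_F$.

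We extend $\phi$ and $\varepsilon$ multiplicatively to paths. For $u,v\in F^0$ set
\[[u,v]=\sum_{p}\varepsilon(p)\,\phi(p)\in K\langle\Sigma\rangle,\]
where $p$ runs over the paths from $u$ to $v$. Distinct paths starting at $u$ have distinct labels, so this sum is finite and no cancellation takes place in it. It is homogeneous of degree $h(v)-h(u)$. Let $C_n(F)$ be the span of all $[u,v]$ with $h(v)-h(u)=n$.

\begin{lemma}\label{lemdual}
For $u\in F^0$ and $g\in K\langle\Sigma\rangle$ we have $u\cdot g=\sum_v\langle g,[u,v]\rangle\,v$. The algebra $A_F$ is graded by word length, and $\dim(A_F)_n=\dim C_n(F)$ for $n\geq1$. In particular, $(A_F)_n\neq0$ if $F$ has a path of length $n$.
\end{lemma}
\begin{proof}
If $g$ is a word, then $u\cdot g=\varepsilon(p)r(p)$ when there is a path $p$ from $u$ with label $g$, and $u\cdot g=0$ otherwise. This gives the formula. Hence $g$ annihilates $V_F$ if and only if it is orthogonal to every $[u,v]$. These polynomials are homogeneous, so the annihilator is graded, and its part of degree $n$ is the orthogonal complement of $C_n(F)$.
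\end{proof}

\begin{example}
Let $F$ be a single infinite path with all signs equal to $1$, as in the modules of Chen. Then each nonzero $[u,v]$ is a word and $A_F$ is a monomial algebra. The sum of the letters moves every vertex one step forward, so $A_F$ is not nil. Nil algebras need parallel paths as in~\eqref{diamond}.
\end{example}

\subsection{A criterion for $A_F$ to be nil}
For $d\in\N$, let $I_d\subseteq K\langle\Sigma\rangle$ be the set of polynomials that vanish identically on $M_d(C)$ for every commutative unital $K$-algebra $C$. It is an ideal, and it is closed under substituting polynomials for the letters. We call an algebra $A$ \emph{universally nil} if $M_m(C)\otimes_KA$ is nil for all $m\in\N$ and all such $C$. A universally nil algebra is nil.

\begin{proposition}\label{propnil}
Let $F$ be a representation graph. Suppose that for every $d\in\N$ there is an $N(d)\in\N$ such that $C_n(F)\subseteq I_d$ for all $n\geq N(d)$. Then $A_F$ is universally nil.
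\end{proposition}
\begin{proof}
Let $b=\sum_{w\in W}b_w\otimes w\in M_m(C)\otimes A_F$, where $W$ is a finite nonempty set of nonempty words. Let $P$ be the set of proper prefixes of the words in $W$, including the empty word $1$. For $a\in\Sigma$ define a $P\times P$ matrix $U_a$ over $M_m(C[t])$ by
\[(U_a)_{p,pa}=1\ \text{ if }pa\in P,\qquad (U_a)_{p,1}=t\,b_{pa}\ \text{ if }pa\in W,\]
with all other entries zero. We regard $U_a$ as an element of $M_d(C[t])$, where $d=m|P|$.

Consider a nonzero term in the $(1,1)$ entry of a product $U_{a_1}\cdots U_{a_n}$. Between two consecutive visits to the index $1$, it runs through the prefixes of one word of $W$. Thus this entry equals $\sum t^j\,b_{w_1}\cdots b_{w_j}$, summed over all factorisations $a_1\cdots a_n=w_1\cdots w_j$ with $w_i\in W$. By linearity, for $g\in K\langle\Sigma\rangle$ and $j\geq1$ the coefficient of $t^j$ in the $(1,1)$ entry of $g(U)$ is
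\begin{equation}\label{coeff}
\sum_{w_1,\dots,w_j\in W}\langle w_1\cdots w_j,\,g\rangle\;b_{w_1}\cdots b_{w_j}.
\end{equation}

Take $j=N(d)$ and $g=[u,v]$. If $h(v)-h(u)<j$, then \eqref{coeff} is zero because each $w_1\cdots w_j$ has length at least $j$. Otherwise $g\in I_d$, so $g(U)=0$ and \eqref{coeff} is again zero. Now \eqref{coeff} is the image of $b^j$ under $\mathrm{id}\otimes\langle\,\cdot\,,[u,v]\rangle$, and the functionals $\langle\,\cdot\,,[u,v]\rangle$ separate the elements of $A_F$ by Lemma~\ref{lemdual}. Hence $b^j=0$.
\end{proof}

\section{Nil algebras of small growth}

In this section the alphabet is $\{x,y\}$, although the notion of a block makes sense for any alphabet.

\subsection{Blocks and substitution}

\begin{definition}
A \emph{block} of \emph{length} $\ell\geq1$ is a finite representation graph $B$ with a vertex $s(B)$ of height $0$ and a vertex $r(B)$ of height $\ell$, such that every vertex lies on a path from $s(B)$ to $r(B)$. We write $[B]=[s(B),r(B)]$. The \emph{width} $\wid(B)$ is the largest number of vertices of the same height.

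A \emph{pair} $(X,Y)$ consists of two blocks of the same length such that $s(X)$ and $s(Y)$ each emit exactly one edge, these edges have sign $1$, and their labels are $x$ and $y$, respectively. The width of the pair is $\max(\wid(X),\wid(Y))$.
\end{definition}

We view a nonempty word as a block consisting of one path with all signs $1$. The \emph{concatenation} $BB'$ of two blocks is obtained by identifying $r(B)$ with $s(B')$ and shifting the heights in $B'$. It is a block, $[BB']=[B][B']$, and its width is $\max(\wid(B),\wid(B'))$.

\begin{lemma}\label{lemD}
For every $d\in\N$ there is a block $D_d$ with $[D_d]\in I_d$.
\end{lemma}
\begin{proof}
Put $N=d^2+1$ and $z_i=x^iy^{N-i}$ for $1\leq i\leq N$. The words $z_\pi=z_{\pi(1)}\cdots z_{\pi(N)}$, for $\pi\in S_N$, are distinct and have length $N^2$. The standard polynomial of degree $N$ is multilinear and alternating, and $M_d(C)$ is spanned over $C$ by $d^2$ elements. Hence $\sum_\pi\sgn(\pi)z_\pi\in I_d$.

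As vertices of $D_d$ take the proper prefixes of the words $z_\pi$, with their lengths as heights, and one more vertex $r(D_d)$ of height $N^2$. For a proper prefix $p$ and a letter $a$, draw an edge with label $a$ from $p$ to $pa$, of sign $1$, if $pa$ is again a proper prefix. Draw an edge with label $a$ from $p$ to $r(D_d)$, of sign $\sgn(\pi)$, if $pa=z_\pi$. Then $[D_d]=\sum_\pi\sgn(\pi)z_\pi$.
\end{proof}

Let $G$ be a block and $(X,Y)$ a pair of length $\ell$. We define $G(X,Y)$ by replacing each edge $f$ of $G$ with a new copy of $X$ or $Y$, according to whether $\phi(f)$ is $x$ or $y$. The ends of the copy are glued to $s(f)$ and $r(f)$, and its first edge is given the sign $\varepsilon(f)$. The heights of the vertices of $G$ are multiplied by $\ell$. We call these vertices \emph{junctions}; they are exactly the vertices whose height is divisible by $\ell$.

Since $X$ and $Y$ begin with different labels, $G(X,Y)$ is again a block. Moreover, $[G(X,Y)]$ is obtained from $[G]$ by substituting $[X]$ for $x$ and $[Y]$ for $y$. If $(P,Q)$ is a pair, then so is $(P(X,Y),Q(X,Y))$, and
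\begin{equation}\label{assoc}
G\big(P(X,Y),Q(X,Y)\big)=\big(G(P,Q)\big)(X,Y).
\end{equation}

\begin{lemma}\label{lemsub}
Let $G$ be a block, $(X,Y)$ a pair of length $\ell$ and width $w$, and $B=G(X,Y)$.
\begin{enumerate}[\upshape(i)]
\item $\wid(B)\leq2\wid(G)\,w$. If $G$ is a word, then $\wid(B)\leq w$.
\item If $1\leq n\leq\ell$, then $\dim C_n(B)\leq4\ell w^2$.
\item If $[X],[Y]\in I_d$ and $n\geq2\ell$, then $C_n(B)\subseteq I_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) At most $2\wid(G)$ edges of $G$ start at a given height, and at most one does if $G$ is a word. Each edge contributes at most $w$ vertices to a given height of $B$.

(ii) Let $h(v)-h(u)=n$. The edges of a path from $u$ to $v$ lie in one copy of $X$ or $Y$, or in two consecutive copies. Group the paths by the copies they use. Up to sign, the contribution of one group to $[u,v]$ is a polynomial $[u',v']$ computed in one of the four blocks $XX$, $XY$, $YX$, $YY$, with $h(u')<\ell$ and $h(v')=h(u')+n$. In each of these blocks there are at most $\ell w$ choices for $u'$, and then at most $w$ choices for $v'$.

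(iii) Let $h(v)-h(u)=n$, and choose $j$ with $h(u)\leq j\ell$ and $(j+1)\ell\leq h(v)$. Then
\[[u,v]=\sum_{u',v'}[u,u']\,[u',v']\,[v',v],\]
where $u'$ and $v'$ run over the junctions of heights $j\ell$ and $(j+1)\ell$. Each $[u',v']$ is a linear combination of $[X]$ and $[Y]$, and $I_d$ is an ideal.
\end{proof}

\subsection{The graph of a sequence of pairs}\label{subseq}
Let $(P_k,Q_k)$, $k\in\N$, be pairs of lengths $\ell_k\geq2$. Starting from $(X_0,Y_0)=(x,y)$, define
\[X_k=P_k(X_{k-1},Y_{k-1}),\qquad Y_k=Q_k(X_{k-1},Y_{k-1}).\]
The pair $(X_k,Y_k)$ has length $n_k=\ell_1\cdots\ell_k\geq2^k$. We denote its width by $w_k$.

Since $P_k$ begins with a single edge of label $x$ and sign $1$, the part of $X_k$ of height at most $n_{k-1}$ is $X_{k-1}$. The union
\[F=X_0\cup X_1\cup X_2\cup\cdots\]
is therefore a representation graph, in which every vertex emits an edge. We call it the \emph{graph of the sequence}. The pair $(xD_d,\,yD_d)$ will be called the $d$-th \emph{cancelling pair}.

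\begin{proposition}\label{propseq}
Let $F$ be the graph of a sequence of pairs and $A=A_F$.
\begin{enumerate}[\upshape(i)]
\item $A_n\neq0$ for all $n\geq1$.
\item If $n_{k-1}<n\leq n_k$, then $\dim A_n\leq4\ell_kw_k^2\,n$.
\item If every cancelling pair occurs in the sequence, then $F$ satisfies the hypothesis of Proposition~\ref{propnil}, and so $A$ is universally nil.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) follows from Lemma~\ref{lemdual}. For the other parts, note that $C_n(F)$ is the increasing union of the spaces $C_n(X_j)$. By \eqref{assoc} and induction, for $j\geq k$ we have $X_j=G(X_k,Y_k)$ for some block $G$. So Lemma~\ref{lemsub} applies to $X_j$ with the pair $(X_k,Y_k)$.

(ii) Lemmas~\ref{lemdual} and~\ref{lemsub}(ii) give $\dim A_n\leq4n_kw_k^2$, and $n_k=\ell_kn_{k-1}<\ell_kn$.

(iii) Suppose that $(P_k,Q_k)$ is the $d$-th cancelling pair. Both $[P_k]$ and $[Q_k]$ lie in $I_d$, which is closed under substitution. Hence $[X_k],[Y_k]\in I_d$. By Lemma~\ref{lemsub}(iii), $C_n(F)\subseteq I_d$ for all $n\geq2n_k$.
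\end{proof}

\subsection{Nil algebras of dimension two}
It remains to space the cancelling pairs far enough apart.

\begin{theorem}\label{thmmain}
Let $K$ be any field and $\omega:\N\to\mathbb R$ a function tending to infinity. There is an infinite-dimensional graded $K$-algebra $A=\bigoplus_{n\geq1}A_n$, generated by two elements of degree one, which is universally nil and satisfies
\[\dim A_n\leq n\,\omega(n)\quad\text{for all sufficiently large }n.\]
\end{theorem}
\begin{proof}
Let $e_d\geq2$ be the length of the $d$-th cancelling pair, and put $c_d=\prod_{i=1}^d2\wid(D_i)$. Choose positive integers $k_1,k_2,\dots$ with $k_{d+1}\geq k_d+2$ and
\begin{equation}\label{choice}
4e_dc_d^2\leq\omega(n)\quad\text{for all }n>2^{k_d-1}.
\end{equation}
Let $(P_k,Q_k)$ be the $d$-th cancelling pair if $k=k_d$, and the pair $(xx,yy)$ for all other $k$. Let $F$ be the graph of this sequence and $A=A_F$. By Proposition~\ref{propseq}, $A$ is infinite-dimensional and universally nil.

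Let $n>n_{k_1-1}$. Define $k$ and $d$ by $n_{k-1}<n\leq n_k$ and $k_d\leq k<k_{d+1}$. By Lemma~\ref{lemsub}(i), only the cancelling pairs can increase the width, so $w_k\leq c_d$. Proposition~\ref{propseq}(ii) gives
\begin{equation}\label{bound}
\dim A_n\leq4\ell_kc_d^2\,n.
\end{equation}
Since $\ell_k\leq e_d$ and $n>n_{k-1}\geq2^{k_d-1}$, the claim follows from \eqref{choice}.
\end{proof}

For the matching lower bound we use three classical results. A finitely generated algebra of Gelfand--Kirillov dimension less than $2$ has dimension $0$ or $1$, by Bergman's gap theorem~\cite[Theorem~2.5]{KL}. Such an algebra satisfies a polynomial identity~\cite{SSW}. A finitely generated nil algebra with a polynomial identity is finite-dimensional~\cite{K}. Therefore
\begin{equation}\label{gap}
\begin{gathered}\text{a finitely generated nil algebra $A$ of infinite dimension}\\ \text{has }\GK A\geq2.\end{gathered}
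\end{equation}

\begin{corollary}\label{cortwo}
Over every field there is a two-generated nil algebra of Gelfand--Kirillov dimension two. It can be chosen graded and prime.
\end{corollary}
\begin{proof}
Take $A$ from Theorem~\ref{thmmain} with $\omega=\log$. Then $\gamma_A(n)=O(n^2\log n)$. By \eqref{gap}, every infinite-dimensional quotient of $A$ has Gelfand--Kirillov dimension two.

A graded ideal has finite codimension if and only if it contains one of the finite-dimensional spaces $A_n$. So by Zorn's lemma some graded ideal is maximal among those of infinite codimension. In the quotient, every nonzero graded ideal contains all components of large degree, so the product of two such ideals is nonzero. Taking components of highest degree shows that the product of any two nonzero ideals is nonzero.
\end{proof}

\begin{corollary}
For every field and every $\omega$ tending to infinity, there is an infinite-dimensional two-generated graded Lie algebra $L$ in which every $\operatorname{ad}a$ is nilpotent and $\dim L_n\leq n\,\omega(n)$ for large $n$.
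\end{corollary}
\begin{proof}
Let $L$ be the Lie subalgebra generated by $x$ and $y$ in the algebra $A$ of Theorem~\ref{thmmain}. If $a^m=0$, then $(\operatorname{ad}a)^{2m-1}=0$. The ordered monomials in a basis of $L$ span $A$, and each basis element is nilpotent. So $L$ cannot be finite-dimensional.
\end{proof}

Our method does not give a constant $\omega$, since the estimate~\eqref{bound} pays for the width of every block $D_d$.

\begin{question}\label{quest}
Is there an infinite-dimensional finitely generated nil algebra $A$ with $\gamma_A(n)=O(n^2)$?
\end{question}

\section{Nil algebras of prescribed growth}\label{secgrowth}

\subsection{The possible Gelfand--Kirillov dimensions}
For $m\geq3$ let $b_m$ be the concatenation of all words of length $m$ in $x$ and $y$, in any order. We call $(xb_m,\,yb_m)$ the $m$-th \emph{mixing pair}. It has length $1+m2^m$ and consists of words.

\begin{lemma}\label{lemlower}
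Let $F$ be the graph of a sequence of pairs in which $(P_k,Q_k)$ is the $m$-th mixing pair, and put $N=n_{k-1}$. Then $\gamma_{A_F}(mN)\geq2^{m-2}N^2$.
\end{lemma}
\begin{proof}
Call a path \emph{leftmost} if it leaves each vertex along the edge labelled $x$ whenever there is one. Let $\mathbf z$ be the label of the infinite leftmost path from the vertex of height $0$. Let $p(n)$ be the number of distinct factors of $\mathbf z$ of length $n$.

If $u$ and $v$ lie on this path, with $u$ before $v$, then the factor read between them is the lexicographically least word in $[u,v]$, where $x<y$. Polynomials with distinct least words are linearly independent. Hence $\dim(A_F)_n\geq p(n)$ by Lemma~\ref{lemdual}.

Let $\theta(x)$ and $\theta(y)$ be the labels of the leftmost paths through $X_{k-1}$ and $Y_{k-1}$, and extend $\theta$ multiplicatively. These two words have length $N$ and begin with $x$ and $y$, respectively. The word $\mathbf z$ begins with $\theta(xb_m)$. So for every word $b$ of length $m-1$, both $\theta(b)x$ and $\theta(b)y$ are factors of $\mathbf z$.

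Let $(m-2)N\leq n<(m-1)N$. The suffix of length $n$ of $\theta(b)$ determines the last $m-2$ letters of $b$. Thus at least $2^{m-2}$ factors of length $n$ extend to the right in two ways, while every factor extends in at least one way. It follows that $p(n+1)\geq p(n)+2^{m-2}$. Summing over these $N$ values of $n$ gives $p((m-1)N)\geq2^{m-2}N$. As $p$ is nondecreasing, the degrees from $(m-1)N+1$ to $mN$ contribute at least $2^{m-2}N^2$ to $\gamma_{A_F}(mN)$.
\end{proof}

\begin{theorem}\label{thmgk}
Let $K$ be any field. For every real $\alpha\geq2$ there is a two-generated graded universally nil $K$-algebra of Gelfand--Kirillov dimension $\alpha$. The set of Gelfand--Kirillov dimensions of finitely generated nil $K$-algebras is $\{0\}\cup[2,\infty]$.
\end{theorem}
\begin{proof}
For $\alpha=2$ use Theorem~\ref{thmmain} with $\omega=\log$, together with \eqref{gap}. Let $\alpha=2+\beta$ with $\beta>0$. Take the sequence from the proof of Theorem~\ref{thmmain} for $\omega=\log$, with $k_1\geq3/\beta$. Successively for $d=1,2,\dots$, replace the pair in position $k_d+1$ by the $m$-th mixing pair, where
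\[N=n_{k_d},\qquad m=\lceil\beta\log N\rceil\geq3.\]
Let $A$ be the algebra of the graph of the new sequence. It is universally nil by Proposition~\ref{propseq}.

Mixing pairs consist of words, so \eqref{bound} still holds. If $k$ is not the position of a mixing pair, it gives $\dim A_n\leq n\log n$ as before. If $k=k_d+1$, then $n>N$ and
\[\ell_k=1+m2^m\leq3mN^\beta\leq3(\beta\log n+1)\,n^\beta,\]
while $4c_d^2\leq\log n$ by \eqref{choice}. Hence $\dim A_n\leq n^{1+\beta+o(1)}$, and $\GK A\leq2+\beta$.

On the other hand, Lemma~\ref{lemlower} gives $\gamma_A(mN)\geq N^{2+\beta}/4$ for infinitely many $N$, and $mN=N^{1+o(1)}$. So $\GK A=2+\beta$.

The value $0$ is attained by nilpotent algebras. The value $\infty$ is attained by applying Theorem~\ref{thmall} below to a free algebra on two generators. No other values occur, by \eqref{gap}.
\end{proof}

\subsection{Growth functions}
Two growth functions $f$ and $g$ are \emph{equivalent} if there is a $c\in\N$ with $f(n)\leq c\,g(cn)$ and $g(n)\leq c\,f(cn)$ for all $n$. To imitate the growth of a given algebra, we insert the blocks $X_k$ between the letters of its normal words.

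\begin{theorem}\label{thmall}
Let $K$ be any field and $B$ a nonzero finitely generated $K$-algebra. There are a finitely generated graded universally nil $K$-algebra $A$ and a constant $c$ such that
\[\gamma_B(n)\leq\gamma_A(3n)\quad\text{and}\quad\gamma_A(n)\leq c\,n^6\,\gamma_B(n)\qquad(n\in\N).\]
In particular, if there is an $e\in\N$ with $n\,\gamma_B(n)\leq\gamma_B(en)$ for all $n$, then $\gamma_A$ is equivalent to $\gamma_B$.
\end{theorem}
\begin{proof}
Let $\Gamma$ be the generating set of $B$, regarded as an alphabet disjoint from $\{x,y\}$. Order the nonempty words in $\Gamma$ by length and then lexicographically. Let $\mathcal L$ consist of those that are not, in $B$, linear combinations of smaller ones. Then $\mathcal L$ is closed under taking nonempty factors, and it has $\gamma_B(n)$ words of length at most $n$.

Let $F$, $X_k$ and $n_k$ be as in the proof of Theorem~\ref{thmmain} for $\omega=\log$. For $i\in\N$ let $2^{\nu(i)}$ be the largest power of $2$ dividing $i$. Put $Z_i=X_k$, where $k$ is largest with $n_k\leq\nu(i)+1$. For $q=q_1\cdots q_m\in\mathcal L$ form the block
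\[H_q=q_1\,Z_1\,q_2\,Z_2\cdots Z_{m-1}\,q_m\]
over $\Gamma\cup\{x,y\}$. Let $H$ be the disjoint union of the $H_q$, and $A=A_H$.

Since $\sum_{i\leq m}\nu(i)\leq m$, the block $H_q$ has length at most $3m$. The polynomials $[H_q]$ are nonzero and have disjoint supports, because deleting $x$ and $y$ from any word of $[H_q]$ leaves $q$. By Lemma~\ref{lemdual}, $\gamma_B(n)\leq\gamma_A(3n)$.

A nonzero polynomial $[u,v]$ of degree $n\geq1$ in $H$ either lies in $C_n(F)$ or has the form
\begin{equation}\label{shape}
g\;q_i\,[Z_i]\,q_{i+1}\cdots[Z_{j-1}]\,q_j\;g'\qquad(i\leq j).
\end{equation}
Here $q_i\cdots q_j\in\mathcal L$, and each of $g,g'$ equals $1$ or lies in some $C_l(F)$.

We check the hypothesis of Proposition~\ref{propnil}. Fix $d$, and choose $N$ with $C_l(F)\subseteq I_d$ for all $l\geq N$. Choose $\nu$ such that $Z_i$ has length at least $N$ whenever $2^\nu$ divides $i$. Suppose that \eqref{shape} is not in $I_d$. Then $g$, $g'$ and $[Z_i],\dots,[Z_{j-1}]$ all have degree less than $N$. So none of $i,\dots,j-1$ is divisible by $2^\nu$, and $j-i<2^\nu$. This forces $n<(2^\nu+1)N$. Hence $C_n(H)\subseteq I_d$ for $n\geq(2^\nu+1)N$, and $A$ is universally nil.

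Next we bound the span of the polynomials \eqref{shape} of degree at most $n$. The factors $g$ and $g'$ lie in a space of dimension $1+\gamma_{A_F}(n)$, and there are at most $\gamma_B(n)$ choices for $q_i\cdots q_j$. Choose $s$ with $n\leq2^s<2n$. At most one of $i,\dots,j-1$ is divisible by $2^s$, and the blocks belonging to the other indices are determined by $i$ modulo $2^s$. The remaining block is some $X_k$ with $n_k\leq n$, which leaves at most $1+\log n$ choices. Therefore
\[\gamma_A(n)\leq\gamma_{A_F}(n)+\big(1+\gamma_{A_F}(n)\big)^2\cdot2n\,(1+\log n)\,\gamma_B(n).\]
As $\gamma_{A_F}(n)=O(n^2\log n)$, this is $O(n^6\gamma_B(n))$.

Finally, applying $n\,\gamma_B(n)\leq\gamma_B(en)$ six times gives $n^6\gamma_B(n)\leq\gamma_B(e^6n)$, which proves the last assertion.
\end{proof}

\appendix

\section{Prime ideals in algebras of quadratic growth}\label{app}

Bell and Smoktunowicz~\cite{BS1} studied whether quadratic growth bounds the length of chains of prime ideals, and obtained positive results for graded algebras. Gelfand--Kirillov dimension two alone is not enough; see the discussion there. We know of no earlier answer without a grading, and we give one here. The main step is Proposition~\ref{propU}. A quadratic lower bound of this kind, with an unspecified positive constant, appears in~\cite{BS2}. What we need is the uniform constant $1/2$.

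In this appendix $A$ is a unital algebra generated by $a_1,\dots,a_g$, and $V=K+\sum_iKa_i$. We again use a module attached to an infinite path, but now the path is generic: its $j$-th edge is $\sum_i\xi_{i,j}a_i$, with indeterminate coefficients.

Let $L=K(\xi_{i,j}\mid1\leq i\leq g,\ j\in\mathbb Z)$, and let $\sigma$ be the $K$-automorphism $\xi_{i,j}\mapsto\xi_{i,j+1}$ of $L$. Let $\mathcal D=L((t;\sigma))$ be the division ring of skew Laurent series, with $t\lambda=\sigma(\lambda)t$. (Using such a ring to house a free algebra goes back to Jategaonkar~\cite{J}.) Put
\[M=\mathcal D\otimes_KA,\qquad p=\sum_i\xi_{i,0}\,t\otimes a_i,\qquad R=M/M(1-p).\]
Then $R$ is a left $\mathcal D$-vector space on which $A$ acts $\mathcal D$-linearly from the left.

\begin{lemma}\label{lemR}
Right multiplication by $1-p$ is injective on $M$. If $A$ is prime and infinite-dimensional, then the natural map $A\to R$ is injective.
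\end{lemma}
\begin{proof}
The ring $M$ embeds in $(L\otimes A)((t;\sigma))$, where $1-p$ has the inverse $\sum_np^n$. This proves the first claim.

Suppose that $a\in A$ lies in $M(1-p)$. Then $\sum_nap^n\in\mathcal D\otimes U$ for a finite-dimensional subspace $U\subseteq A$. The coefficient of $t^n$ in this series is
\[\sum_{i_1,\dots,i_n}\xi_{i_1,0}\,\xi_{i_2,1}\cdots\xi_{i_n,n-1}\otimes a\,a_{i_1}\cdots a_{i_n}.\]
The monomials in the $\xi_{i,j}$ are linearly independent over $K$, so $aA\subseteq U$. A nonzero right ideal of a prime algebra is a faithful module, so it cannot be finite-dimensional if $A$ is not. Hence $a=0$.
\end{proof}

The next lemma is a standard step in Goldie theory. We write $\ann(c)$ for the right annihilator of $c$.

\begin{lemma}\label{lemreg}
If a prime ring $A$ embeds in a simple artinian ring, then every nonzero ideal $I$ of $A$ contains an element $c$ with $\ann(c)=0$.
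\end{lemma}
\begin{proof}
The ring $A$ inherits both chain conditions on right annihilators. In particular it has no nonzero nil right ideals, by Utumi's lemma~\cite[(10.29)]{Lam}. Among the $c\in I$ with $\ann(c)=\ann(c^2)$, choose one with $\ann(c)$ minimal.

Suppose that $\ann(c)\neq0$. Then the right ideal $\ann(c)\cap I$ is nonzero, so it contains a non-nilpotent element. A suitable power $b$ of this element satisfies $\ann(b)=\ann(b^2)$, and $cb=0$.

If $(c+b)z=0$, then $c^2z=0$, so $cz=0$ and $bz=0$. Thus $\ann(c+b)=\ann(c)\cap\ann(b)$. If $(c+b)^2z=0$, it follows that $c(c+b)z=b(c+b)z=0$, which gives first $cz=0$ and then $bz=0$. So $\ann(c+b)=\ann((c+b)^2)$. But $b$ lies in $\ann(c)$ and not in $\ann(c+b)$, contradicting minimality.
\end{proof}

\begin{proposition}\label{propU}
Let $A$ be prime with $\GK A>1$, and let $0\neq z\in A$. Then $W_n=\sum_{i+j\leq n}V^izV^j$ satisfies $\dim W_n\geq n^2/2-O(n)$.
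\end{proposition}
\begin{proof}
Let $R_n$ be the $\mathcal D$-span of the image of $V^nz$ in $R$. Then $R_{n+1}=VR_n$, and $R_0\neq0$ by Lemma~\ref{lemR}.

Suppose first that $R_n\neq R_{n+1}$ for all $n$. Choose $b_i\in V^iz$, for $i\in\N_0$, whose images in $R$ are linearly independent over $\mathcal D$. Then the elements $b_i(1-p)^j$ of $M$ are linearly independent over $\mathcal D$. Indeed, in a nontrivial relation we could cancel the lowest power of $1-p$ that occurs, by Lemma~\ref{lemR}, and then pass to $R$. The elements with $i+j\leq n$ lie in $\mathcal D\otimes W_n$. Hence $\dim W_n\geq\binom{n+2}{2}$.

Suppose now that $R_k=R_{k+1}$ for some $k$. Then $R_k$ is an $A$-module of finite dimension over $\mathcal D$. Its annihilator $Q$ in $A$ satisfies $Qz=0$ by Lemma~\ref{lemR}, so $Q=0$ because $A$ is prime. Thus $A$ embeds in the simple artinian ring $\operatorname{End}_{\mathcal D}(R_k)$. By Lemma~\ref{lemreg}, some $W_e$ contains an element $c$ with $\ann(c)=0$. Since $cV^{n-e}\subseteq W_n$, we get $\dim W_n\geq\dim V^{n-e}$.

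Bergman's lemma~\cite[Lemma~2.4]{KL} shows that the growth of $A$ is at most linear if $\dim V^l-\dim V^{l-1}\leq l$ for some $l\geq1$. As $\GK A>1$, this never happens. Therefore $\dim V^{n-e}\geq\binom{n-e+2}{2}$.
\end{proof}

\begin{theorem}
Let $A$ be a finitely generated unital algebra over any field, and suppose that $\kappa=\liminf_n\dim V^n/n^2$ is finite. Then $A$ has at most $2\kappa$ prime ideals $P$ with $\GK A/P>1$. The classical Krull dimension of $A$ is at most $2\kappa+1$.
\end{theorem}
\begin{proof}
Let $P_1,\dots,P_m$ be distinct such primes, numbered so that $P_i\not\subseteq P_j$ for $i<j$. Put $J_0=A$ and $J_j=P_1\cap\dots\cap P_j$. Since $P_j$ is prime, there is an element $z_j\in J_{j-1}\setminus P_j$.

By Proposition~\ref{propU}, applied to the image of $z_j$ in $A/P_j$, the image of $V^n\cap J_{j-1}$ in $A/P_j$ has dimension at least $n^2/2-O(n)$. The kernel of this map is $V^n\cap J_j$. Summing over $j$ gives $\dim V^n\geq mn^2/2-O(n)$, so $m\leq2\kappa$.

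A finitely generated prime algebra of Gelfand--Kirillov dimension one satisfies a polynomial identity~\cite{SSW}. So each of its nonzero ideals contains a regular element, and its proper quotients are finite-dimensional~\cite[Proposition~3.15]{KL}. A finite-dimensional prime algebra is simple. Hence a chain of primes has at most two members $P$ with $\GK A/P\leq1$, and at most $2\kappa+2$ members in all.
\end{proof}

Both bounds are attained by the polynomial ring in two variables, for which $\kappa=1/2$.

\begin{thebibliography}{99}

\bibitem{AAJZ} A. Alahmadi, H. Alsulami, S. K. Jain, E. Zelmanov, \emph{Algebras and semigroups of locally subexponential growth}, J. Algebra \textbf{503} (2018).

\bibitem{Ba} L. Bartholdi, \emph{Branch rings, thinned rings, tree enveloping rings}, Israel J. Math. \textbf{154} (2006), 93--139.

\bibitem{BS1} J. P. Bell, A. Smoktunowicz, \emph{The prime spectrum of algebras of quadratic growth}, J. Algebra \textbf{319} (2008), 414--431.

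\bibitem{BS2} J. P. Bell, A. Smoktunowicz, \emph{Extended centres of finitely generated prime algebras}, Comm. Algebra \textbf{38} (2010).

\bibitem{BY} J. P. Bell, A. A. Young, \emph{On the Kurosh problem for algebras over a general field}, J. Algebra \textbf{342} (2011), 265--281.

\bibitem{C} X.-W. Chen, \emph{Irreducible representations of Leavitt path algebras}, Forum Math. \textbf{27} (2015), 549--574.

\bibitem{G} E. S. Golod, \emph{On nil-algebras and finitely approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 273--276.

\bibitem{GZ} B. Greenfeld, E. Zelmanov, \emph{Nil algebras, Lie algebras and wreath products with intermediate and oscillating growth}, arXiv preprint (2022).

\bibitem{HPS} R. Hazrat, R. Preusser, A. Shchegolev, \emph{Irreducible representations of Leavitt algebras}, arXiv preprint (2021).

\bibitem{J} A. V. Jategaonkar, \emph{Ore domains and free algebras}, Bull. London Math. Soc. \textbf{1} (1969), 45--46.

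\bibitem{K} I. Kaplansky, \emph{Rings with a polynomial identity}, Bull. Amer. Math. Soc. \textbf{54} (1948), 575--580.

\bibitem{KL} G. R. Krause, T. H. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised edition, Grad. Stud. Math. 22, Amer. Math. Soc., 2000.

\bibitem{Lam} T. Y. Lam, \emph{A first course in noncommutative rings}, second edition, Grad. Texts in Math. 131, Springer, 2001.

\bibitem{LS} T. H. Lenagan, A. Smoktunowicz, \emph{An infinite dimensional affine nil algebra with finite Gelfand--Kirillov dimension}, J. Amer. Math. Soc. \textbf{20} (2007), 989--1001.

\bibitem{LSY} T. H. Lenagan, A. Smoktunowicz, A. A. Young, \emph{Nil algebras with restricted growth}, Proc. Edinb. Math. Soc. \textbf{55} (2012), 461--475.

\bibitem{N} N. Nisan, \emph{Lower bounds for non-commutative computation}, Proc. 23rd ACM Symposium on Theory of Computing (1991), 410--418.

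\bibitem{Sch} M. P. Sch\"utzenberger, \emph{On the definition of a family of automata}, Information and Control \textbf{4} (1961), 245--270.

\bibitem{SSW} L. W. Small, J. T. Stafford, R. B. Warfield, \emph{Affine algebras of Gelfand--Kirillov dimension one are PI}, Math. Proc. Cambridge Philos. Soc. \textbf{97} (1985), 407--414.

\bibitem{SB} A. Smoktunowicz, L. Bartholdi, \emph{Jacobson radical non-nil algebras of Gel'fand--Kirillov dimension 2}, Israel J. Math. \textbf{194} (2013), 597--608.

\bibitem{Z} E. Zelmanov, \emph{Some open problems in the theory of infinite dimensional algebras}, J. Korean Math. Soc. \textbf{44} (2007), 1185--1195.

\end{thebibliography}

\end{document}
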